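\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem*{Conjecture}{Conjecture}
\newtheorem*{UnnumberedTheorem}{Theorem}

\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}[1]{\left(#1\right)}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\baselineskip=17pt

\title[Sums of Polynomial Values on Cartesian Products]{The Growth Exponent for Sums of Polynomial Values on Cartesian Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sums of $k$ numbers of the form $(a-b)^d$, with $a,b\in\{1,\dots,n\}$, take $O_k(n^d)$ values. We show that for $k$ large in terms of $d$ and $\eps$, every set of $n$ real numbers yields $\Omega(n^{d-\eps})$ such sums, and we find the best possible exponent for polynomials in two variables of each rank. The proof includes a diameter-free form of Vinogradov's mean value theorem, in every degree, whose saving tends to the conjectured one as the number of variables grows.
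\end{abstract}

\maketitle

\section{Introduction}

For a real polynomial $F(x,y)$ and finite sets $A,B\subset\RR$, write $F(A,B)$ for the image of $A\times B$, so that the $k$-fold sumset of this image is
\[kF(A,B)=\{F(a_1,b_1)+\dots+F(a_k,b_k):a_i\in A,\ b_i\in B\}.\]
Suppose $|A|=|B|=n$. Elekes and R\'onyai \cite{ER} proved that $F(A,B)$ has superlinear size unless $F$ is a sum or a product in disguise. The image itself has at most $n^2$ elements, but its sumsets can be much larger, and the problem we consider is what power of $n$ they are forced to reach. For $F=xy$ the answer is $n^2$, by Solymosi's method \cite{So,Ba}. For $F=(x-y)^2$ it is $n^2$ again, and by Guth and Katz \cite{GK} two summands come within a logarithm of this when $A=B$.

Much less is known beyond the quadratic threshold, which is the subject of \cite{BRZ}. Arguments based on convexity give exponents between $2$ and $3$ for certain functions \cite{HRS,RW}. Hanson, Roche-Newton and Rudnev \cite{HRR} and Bradshaw \cite{Br} reach the exponent $d$ for sums and differences of $d$th powers, but their bounds decay polynomially in the doubling constant of the set being raised to the $d$th power. Large exponents are also available for specially built polynomials in many variables \cite{GaK}. To our knowledge, the correct exponent for $(x-y)^d$ on arbitrary sets has not been determined for any $d\geq 3$.

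Here we determine it for every $d$. If $F=\sum c_{ij}x^iy^j$, call the rank of the matrix $(c_{ij})_{i,j\geq 1}$ the \emph{rank} of $F$. Terms involving only one variable are thus ignored.

\begin{UnnumberedTheorem}[Main theorem]
Given $d\geq 2$ and $\eps>0$, there is an integer $k$ with the following property. If $F$ has degree at most $d$ and rank $r\geq 1$, and $A,B\subset\RR$ are finite sets with more than $d$ elements each, then
\[|kF(A,B)|\gg_{d,\eps}\lr{|A||B|}^{\frac{r+1}{2}-\eps}.\]
\end{UnnumberedTheorem}

If $f$ has degree $d$ then $f(x-y)$ has rank $d-1$, because $c_{ij}$ vanishes for $i+j>d$ and does not vanish for $i+j=d$. In this case the bound reads $n^{d-2\eps}$. When $f$ has integer coefficients and $A=B=\{1,\dots,n\}$, there are only $O_{k,f}(n^d)$ sums. So the exponent $(r+1)/2$ is the best possible for each rank, although an individual polynomial may grow faster.

One consequence concerns distinct distances in other norms. Let $\Delta_p(A^k)$ be the set of $\ell_p$ distances spanned by the cartesian power $A^k\subset\RR^k$. For integral $p$ the grid $\{1,\dots,n\}^k$ spans $O_k(n^p)$ distances, and in high dimension no other cartesian power does appreciably better.

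\begin{UnnumberedTheorem}[$\ell_p$ distances, integral $p$]
Let $p\geq 2$ be an integer and let $\eps>0$. If $k$ is large in terms of $p$ and $\eps$, then $|\Delta_p(A^k)|\gg_{p,\eps}|A|^{p-\eps}$ for every finite $A\subset\RR$.
\end{UnnumberedTheorem}
\begin{proof}
We may assume $|A|\geq 2p+2$. Let $A^+$ and $A^-$ be the upper and lower halves of $A$, and put $F=(x-y)^p$. Every element of $kF(A^+,A^-)$ is the $p$th power of an element of $\Delta_p(A^k)$, so the main theorem applies.
\end{proof}

For the remaining values of $p$ the exponent is infinite.

\begin{UnnumberedTheorem}[$\ell_p$ distances, non-integral $p$]
Let $p>1$ be a real number which is not an integer, and let $b>0$. If $k$ is large in terms of $p$ and $b$, then $|\Delta_p(A^k)|\gg_{p,b}|A|^{b}$ for every finite $A\subset\RR$.
\end{UnnumberedTheorem}

The plan of the proof comes from Hanson \cite{H}. He noticed that a signed sum of four squared differences is twice a product of two differences. He then bounded sums of such products from below using theorems of Solymosi and Ungar, and removed the signs with the Pl\"unnecke-Ruzsa inequality. For a polynomial of rank $r$, the same signed sum is a dot product between chords of two curves in $\RR^r$. We will show that sums and differences of dot products between sets $U,V\subset\RR^r$ take at least $(|U||V|)^{1/r}$ values. What is left is to show that $n$ points on a curve in $\RR^r$ have an iterated sumset of size about $n^\kappa$, where here and throughout
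\[\kappa=\frac{r(r+1)}{2}.\]
For a curve $\gamma$ in $\RR^r$, let $J_s(A)$ be the number of solutions of
\begin{equation}\label{System}
\gamma(x_1)+\dots+\gamma(x_s)=\gamma(y_1)+\dots+\gamma(y_s),\qquad x_i,y_i\in A.
\end{equation}
For sets of integers which are not too sparse, the required estimate is the weighted form of Vinogradov's mean value theorem \cite{BDG,W1}.

\begin{Theorem}[Bourgain-Demeter-Guth, Wooley]\label{Vinogradov}
Let $\gamma(x)=(x,\dots,x^r)$, $s\geq\kappa$ and $A\subset\{1,\dots,N\}$. Then $J_s(A)\ll_{r,s,\eps}N^\eps|A|^{2s-\kappa}$.
\end{Theorem}

The factor $N^\eps$ makes this useless for a general set. The problem of removing the dependence on the diameter was raised for $r=2$ by Bourgain and Demeter \cite{BD}, and is discussed for all $r$ by Wooley \cite{W2}. After work of Mudgal \cite{M}, the case $r=2$ was settled by Cushman, Demeter and Wu \cite{CDW}. We know of no earlier diameter-free estimate in which the saving over $|A|^{2s}$ grows faster than linearly in $r$. With many variables, we obtain all but $\eps$ of the optimal saving $\kappa$. Call a polynomial curve $\gamma=(g_1,\dots,g_r)$ \emph{non-degenerate} if $1,g_1,\dots,g_r$ are linearly independent.

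\begin{UnnumberedTheorem}[Mean values]
Let $\gamma$ be a non-degenerate polynomial curve in $\RR^r$ of degree at most $d$, and let $\eps>0$. If $s$ is large in terms of $d$ and $\eps$, then every finite $A\subset\RR$ satisfies
\[J_s(A)\ll_{d,s,\eps}|A|^{2s-\kappa+\eps},\]
and so, by Cauchy-Schwarz, $|s\gamma(A)|\gg_{d,s,\eps}|A|^{\kappa-\eps}$.
\end{UnnumberedTheorem}

In this theorem and in the main theorem, the number of summands depends on $\eps$. In particular we do not prove the full diameter-free conjecture, which asks for the same conclusion at the critical number of variables.

\begin{Conjecture}[Diameter-free Vinogradov]
For $\gamma(x)=(x,\dots,x^r)$ and every finite $A\subset\RR$, one has $J_\kappa(A)\ll_{r,\eps}|A|^{\kappa+\eps}$.
\end{Conjecture}

Were it true, the argument below would give the main theorem for $f(x-y)$ with a number of summands depending only on the degree, provided differences are allowed as well as sums.

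\section{Proofs}

We begin by extending Hanson's identity \cite[Lemma 1]{H}, which is the case $F=(x-y)^2$ of the following.

\begin{Lemma}\label{Differencing}
If $F$ has degree at most $d$ and rank $r\geq1$, there are non-degenerate polynomial curves $\gamma$ and $\sigma$ in $\RR^r$, of degree at most $d$, such that
\[F(a,b)+F(a',b')-F(a',b)-F(a,b')=(\gamma(a)-\gamma(a'))\cdot(\sigma(b)-\sigma(b')).\]
\end{Lemma}
\begin{proof}
Factor $(c_{ij})_{1\leq i,j\leq d}$ as $PQ^T$, where $P$ and $Q$ are $d\times r$ matrices of rank $r$. The curves $\gamma(x)=(x,\dots,x^d)P$ and $\sigma(y)=(y,\dots,y^d)Q$ are non-degenerate. Moreover $F(x,y)-\gamma(x)\cdot\sigma(y)$ is a function of $x$ plus a function of $y$, and these cancel on the left hand side.
\end{proof}

The minus signs will be removed by the following inequality, for which see \cite{P}.

\begin{Theorem}[Pl\"unnecke-Ruzsa]\label{PlunneckeRuzsa}
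If $Y\subset\RR$ is finite and $|Y+Y|\leq K|Y|$, then $|mY-mY|\leq K^{2m}|Y|$ for all $m\geq 1$.
\end{Theorem}

Next we need a sum-product estimate for dot products. In dimension one it is the familiar device of fitting small numbers into the gaps of a set, as in \cite{HRR}. Higher dimensions follow by splitting the space whenever two differences are orthogonal.

\begin{Lemma}\label{DotProducts}
Let $U$ and $V$ be finite sets, each of which spans $\RR^r$, and suppose the finite set $\Lambda$ contains $u\cdot v$ for all $u\in U$ and $v\in V$. Then
\[|U||V|\leq|2^{r+1}\Lambda-2^{r+1}\Lambda|^r.\]
\end{Lemma}
\begin{proof}
We induct on $r$. Let $r=1$. If $|U|=1$ then $|V|\leq|\Lambda|$. Otherwise let $h$ be the least positive element of $U-U$, and let $v_0\neq 0$ be an element of $V$ of greatest absolute value. The map $(u,v)\mapsto 3v_0u+hv$ takes $U\times V$ into $4\Lambda-\Lambda$. It is injective, since for $u\neq u'$ we have
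\[|3v_0(u-u')|\geq 3h|v_0|>h|v-v'|.\]
Hence $|U||V|\leq|4\Lambda-4\Lambda|$.

Now let $r\geq 2$, so that $|U|,|V|\geq2$. Suppose first that no non-zero vector of $U-U$ is orthogonal to a non-zero vector of $V-V$. Taking the dot product with a non-zero vector of $U-U$ then injects $V$ into $\Lambda-\Lambda$. The same holds for $U$, so $|U||V|\leq|\Lambda-\Lambda|^2$, which is enough.

Otherwise there is a non-zero $u\in U-U$ for which $V_1=(V-V)\cap u^\perp$ spans a non-zero subspace $E_1$. Let $U_2=(U-U)\cap E_1^\perp$, and let $E_2$ be its span, which contains $u$. The subspaces $E_1$ and $E_2$ are orthogonal, so their dimensions satisfy $r_1,r_2\geq 1$ and $r_1+r_2\leq r$. Let $U_1$ be the orthogonal projection of $U$ to $E_1$, and $V_2$ that of $V$ to $E_2$. Two points of $U$ with the same projection differ by an element of $U_2$. Two points of $V$ with the same projection differ by a vector orthogonal to $u$, hence by an element of $V_1$. Therefore
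\[|U||V|\leq|U_1||V_1|\cdot|U_2||V_2|.\]
For $i=1,2$, both $U_i$ and $V_i$ span $E_i$, and their dot products lie in $\Lambda-\Lambda$. By induction, $|U_i||V_i|\leq|2^{r_i+2}\Lambda-2^{r_i+2}\Lambda|^{r_i}$. As $r_i+2\leq r+1$, this completes the proof.
\end{proof}

We turn to mean values. The idea is that decoupling loses little on a set which branches at few scales, while a set which branches at many scales contains a deep Cantor set, on which (\ref{System}) has few solutions for a simpler reason. This dichotomy is modelled on the one between shallow trees and large binary subtrees used by P\'alv\"olgyi and Zhelezov \cite{PZ} in their proof of the Bourgain-Chang theorem \cite{BC}.

With the curve $\gamma$ understood, put $\|S\|_{2s}=J_s(S)^{1/2s}$ and $E_S(\xi)=\sum_{x\in S}e^{2\pi i\gamma(x)\cdot\xi}$. For any $w\geq 0$ with integral one, expanding the power and using the Riemann-Lebesgue lemma gives
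\begin{equation}\label{Mean}
J_s(S)=\lim_{R\to\infty}R^{-r}\int_{\RR^r}|E_S(\xi)|^{2s}w(\xi/R)\,d\xi.
\end{equation}
It follows that $\|\cdot\|_{2s}$ is subadditive on disjoint unions, and that $J_s(S)\leq|S|^{2s-2\kappa}J_\kappa(S)$ for $s\geq\kappa$. In the same way, H\"older's inequality shows that if the $2s$ variables in (\ref{System}) are confined to sets $S_1,\dots,S_{2s}$, then there are at most $\prod_i\|S_i\|_{2s}$ solutions. Note also that $J_s$ is unchanged when $\gamma$ is composed with an invertible affine map of $\RR^r$.

Say that a smooth curve $\gamma:[0,1]\to\RR^r$ is \emph{$M$-regular} if
\[\|\gamma\|_{C^{r+1}}\leq M\quad\text{and}\quad|\det(\gamma'(t),\dots,\gamma^{(r)}(t))|\geq 1/M\quad\text{for all }t.\]
If in addition its first coordinate is $t$, call it an \emph{$M$-regular graph}. We quote two results from harmonic analysis. The first is the decoupling theorem of \cite{BD,BDG}, in the form given in \cite[Theorem 1.2 and Lemma 3.6]{GLYZ}.

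\begin{Theorem}[Decoupling]\label{Decoupling}
Let $\gamma$ be $M$-regular, let $C_0,\delta>0$, and let $H$ be a power of two. Cut $[0,1]$ into $H$ equal intervals $I$, with centres $c_I$. If $f_I$ are Schwartz functions with Fourier support in
\[\Big\{\gamma(c_I)+\sum_{i=1}^r\lambda_i\gamma^{(i)}(c_I):|\lambda_i|\leq C_0H^{-i}\Big\},\]
then $\|\sum_If_I\|_{L^{2\kappa}}^2\ll_{r,M,C_0,\delta}H^\delta\sum_I\|f_I\|_{L^{2\kappa}}^2$.
\end{Theorem}

The second is the Littlewood-Paley inequality \cite[Chapter IV]{St} in the first variable, combined with Minkowski's inequality.

\begin{Theorem}[Littlewood-Paley]\label{LP}
Let $2\leq q<\infty$ and $c\in\RR$. For finitely many integers $j$, let $f_j$ be a Schwartz function on $\RR^r$ with Fourier support in $\{t:2^{j-1}\leq|t_1-c|\leq 2^{j+2}\}$. Then $\|\sum_jf_j\|_{L^q}^2\ll_q\sum_j\|f_j\|_{L^q}^2$.
\end{Theorem}

Together they let us cut a set at every scale around a given point, while paying only once.

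\begin{Corollary}\label{Cells}
Let $\gamma$ be an $M$-regular graph, let $S\subset[0,1]$ be finite, let $c\notin S$, and let $H$ be a power of two. Partition each of the intervals
\[I_j^\pm=\{t\in[0,1]:2^j\leq\pm(t-c)<2^{j+1}\}\]
into $H$ intervals of equal length, called cells. Then for every $\delta>0$,
\[\|S\|_{2\kappa}^2\ll_{r,M,\delta}H^\delta\sum_{\text{cells }Q}\|S\cap Q\|_{2\kappa}^2.\]
\end{Corollary}
\begin{proof}
In (\ref{Mean}) take $s=\kappa$ and $w=|\psi|^{2\kappa}$, where $\psi$ is a suitably normalized Schwartz function with compact Fourier support. For $S'\subset S$, the Fourier support of $E_{S'}(\xi)\psi(\xi/R)$ lies within $O(1/R)$ of $\gamma(S')$. Applying Theorem \ref{LP} on each side of $c$ and letting $R\to\infty$, we get
\[\|S\|_{2\kappa}^2\ll_r\sum_{j,\pm}\|S\cap I_j^\pm\|_{2\kappa}^2.\]
It remains to split each $I_j^\pm$ of positive length into its cells. Let its endpoints be $t_0$ and $t_0+\ell$, let $L$ be the matrix with columns $\ell^i\gamma^{(i)}(t_0)$ for $1\leq i\leq r$, and put
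\[\tilde\gamma(u)=L^{-1}(\gamma(t_0+\ell u)-\gamma(t_0)),\qquad u\in[0,1].\]
The first $r$ derivatives of $\tilde\gamma$ at $0$ are the standard basis vectors, and $\tilde\gamma^{(r+1)}=O_{r,M}(\ell)$ because $\|L^{-1}\|\ll_{r,M}\ell^{-r}$. The determinant of its first $r$ derivatives is a ratio of two values of the corresponding determinant for $\gamma$. So $\tilde\gamma$ is $M'$-regular, with $M'$ depending only on $r$ and $M$. By Taylor's theorem, for a large enough $C_0=C_0(r,M)$ the arc of $\tilde\gamma$ over each cell lies in the interior of the corresponding box in Theorem \ref{Decoupling}. We apply that theorem and let $R\to\infty$ once more.
\end{proof}

Fix an integer $s\geq2$. A \emph{Cantor set of depth $0$} is a single real number. A \emph{Cantor set of depth $D+1$} is a union of two Cantor sets $T_0,T_1$ of depth $D$ with
\[\dist(T_0,T_1)>s\max\{\diam T_0,\diam T_1\}.\]
A Cantor set of depth $D$ has $2^D$ elements. In the next three statements, $\gamma$ is an $M$-regular graph and all sets are finite subsets of $[0,1]$.

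\begin{Lemma}\label{Deep}
If $T$ is a Cantor set of depth $D$ then $J_s(T)\leq s^{-D/2}|T|^{2s}$.
\end{Lemma}
\begin{proof}
This is clear for $D=0$. Otherwise write $T=T_0\cup T_1$ as above. The two halves have disjoint convex hulls, and we take $T_1$ to be on the right. A solution of (\ref{System}) satisfies $\sum(x_i-y_i)=0$. Suppose that $T_1$ contains more of the $x_i$ than of the $y_i$. We can then reorder the $y_i$ so that each pair $x_i,y_i$ either lies in a single half, or has $x_i\in T_1$ and $y_i\in T_0$, with the latter occurring at least once. This gives
\[\sum_i(x_i-y_i)\geq\dist(T_0,T_1)-s\max\{\diam T_0,\diam T_1\}>0,\]
a contradiction. By symmetry, $T_1$ contains equally many variables from each side. There are $\binom{2s}{s}\leq4^ss^{-1/2}$ such ways to assign the variables to halves, and by H\"older's inequality each accounts for at most $\max\{J_s(T_0),J_s(T_1)\}$ solutions. Now induct on $D$.
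\end{proof}

\begin{Lemma}\label{Shallow}
For $\delta>0$ there is a constant $C=C(r,M,\delta)\geq1$, independent of $s$, such that if $S$ contains no Cantor set of depth $D+1$ then
\[\|S\|_{2\kappa}^2\leq(Cs^\delta)^D|S|.\]
\end{Lemma}
\begin{proof}
We induct on $D$. If $D=0$ then $|S|\leq1$. Let $D\geq1$. We may assume that $S$ contains a Cantor set of depth $D$, and we choose one, $T$, of least diameter. This diameter is positive, so there is a point $c\notin S$ in the convex hull of $T$. Form the cells of Corollary \ref{Cells} around $c$, where $H$ is the power of two with $2s<H\leq4s$.

Suppose some cell $Q\subset I_j^\pm$ contains a Cantor set $T'\subset S$ of depth $D$. Then $\diam T\leq\diam T'\leq2^j/H$, and so
\[\dist(T,T')\geq2^j-\diam T\geq(H-1)\diam T'>s\diam T'.\]
This makes $T\cup T'$ a Cantor set of depth $D+1$, which is impossible. So the inductive hypothesis applies to every $S\cap Q$, and Corollary \ref{Cells} gives, for a suitable $C$,
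\[\|S\|_{2\kappa}^2\leq Cs^\delta\sum_Q(Cs^\delta)^{D-1}|S\cap Q|=(Cs^\delta)^D|S|.\qedhere\]
\end{proof}

Each level of depth thus costs a very small power of $s$ in Lemma \ref{Shallow}, and earns a fixed power of $s$ in Lemma \ref{Deep}.

\begin{Corollary}\label{RegularCase}
Let $\eps>0$. If $s$ is large in terms of $r$, $M$ and $\eps$, then $J_s(S)\leq4^s|S|^{2s-\kappa+\eps}$ for every $S$.
\end{Corollary}
\begin{proof}
Put $\delta=\eps/(4\kappa^2)$, take $C$ from Lemma \ref{Shallow}, and suppose $s\geq\max\{2,\kappa\}$ and $s^\delta\geq C$. Let $n=|S|\geq1$ and $D=\lfloor2\kappa\log n/\log s\rfloor$, so that $s^D\leq n^{2\kappa}<s^{D+1}$. Remove Cantor sets of depth $D+1$ from $S$, one at a time, until the remaining set $S_0$ contains none. By Lemma \ref{Deep}, each removed set $T$ has $\|T\|_{2s}\leq|T|n^{-\kappa/2s}$. Hence
\[\|S\|_{2s}\leq n^{1-\kappa/2s}+\|S_0\|_{2s}.\]
On the other hand, Lemma \ref{Shallow} gives
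\[J_s(S_0)\leq n^{2s-2\kappa}J_\kappa(S_0)\leq n^{2s-\kappa}s^{2\delta\kappa D}\leq n^{2s-\kappa+\eps}.\qedhere\]
\end{proof}

Now let $\gamma=(g_1,\dots,g_r)$ be a non-degenerate polynomial curve of degree at most $d$, so that $r\leq d$. The polynomial $W=\det(\gamma',\dots,\gamma^{(r)})$ is the Wronskian of the linearly independent polynomials $g_1',\dots,g_r'$, so it is not identically zero. Let $Z$ be the set of complex roots of $g_1'W$, which has $O_d(1)$ elements. Call a closed interval $I$ \emph{good} if its length $|I|$ is positive and every point of $Z$ is at distance at least $2|I|$ from it.

\begin{Lemma}\label{Good}
There is an $M=M(d)$ such that the restriction of $\gamma$ to any good interval becomes an $M$-regular graph after a change of parameter and an invertible affine map of $\RR^r$.
\end{Lemma}
\begin{proof}
Rescale so that the interval is $[0,1]$. Then $g_1'W$ has no root in the disc $|z|<2$. Apply the Gram-Schmidt process to the coefficient vectors of $g_1',\dots,g_r'$. This replaces $\gamma$ by an invertible linear image, and multiplies $g_1'$ and $W$ by non-zero constants.

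Consider the family of all orthonormal tuples $(g_1',\dots,g_r')$ of polynomials of degree less than $d$ for which $g_1'W$ has no root in $|z|<2$. A limit of such tuples is orthonormal, so its $g_1'W$ is not identically zero, and then by Hurwitz's theorem it has no root in the disc. The family is therefore compact. It follows that on $[0,1]$ we have $|g_1'|,|W|\gg_d1$, while all derivatives of $\gamma$ are $O_d(1)$.

Translate so that $\gamma(0)=0$, divide the first coordinate by $g_1(1)$, and use $t=g_1(x)/g_1(1)$ as the parameter. We have $1\ll_d|g_1(1)|\ll_d1$, and the first $r+1$ derivatives of $x$ with respect to $t$ are $O_d(1)$. The determinant is multiplied by $(dx/dt)^\kappa/g_1(1)$, so it remains bounded away from zero.
\end{proof}

A set may need a great many good intervals to cover it, but only if it contains something like a long geometric progression. Call $T=\{x_1,\dots,x_t\}$ \emph{lacunary} if, for some real $w$, the numbers $|g_1(x_i)-w|$ are positive and each is at least $2s$ times the one before. In that case
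\begin{equation}\label{Lacunary}
J_s(T)\leq s!\,t^s.
\end{equation}
Indeed, subtract $w$ from each term in the first coordinate of (\ref{System}), and cancel variables common to both sides. If any terms survived, the largest would outweigh the at most $2s-1$ smaller ones. So the $y_i$ are a permutation of the $x_i$.

\begin{Lemma}\label{Covering}
A finite set $S\subset\RR$ with no lacunary subset of size $t$ can be partitioned into $O_{d,s}(t)$ parts, each of which is a single point or lies in a good interval.
\end{Lemma}
\begin{proof}
We may assume $Z$ is not empty. Let $Z_0$ be the set of real parts of its elements, and make each point of $S\cap Z_0$ a part of its own. Classify the other $x\in S$ according to a nearest point $c\in Z_0$, the sign of $x-c$, and the integer $j$ with $2^j\leq|x-c|<2^{j+1}$. A class lies in an interval of length $2^j$, and its points are at distance at least $2^j$ from $Z$. If we cut this interval into thirds, each third which meets the class is good. So it suffices to show that, for fixed $c$, only $O_{d,s}(t)$ values of $j$ occur.

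Choose a point $c+u_j\in S$ for each $j$ that occurs, and write $g_1(c+u)-g_1(c)=\sum_{i=1}^da_iu^i$. Two given non-zero terms of this sum are within a factor $2d$ of each other in absolute value for only $O_d(1)$ of the $u_j$. Discard all such $j$. For each remaining $j$ there is an $i$ with $a_i\neq0$ and
\[\tfrac12|a_iu_j^i|\leq|g_1(c+u_j)-g_1(c)|\leq2|a_iu_j^i|.\]
Group these $j$ according to $i$ and to their residue modulo $\lceil\log_2(16s)\rceil$. Within a group, successive values of $|u_j|$ grow by a factor of at least $8s$, so the corresponding points form a lacunary set. Hence each of the $O_{d,s}(1)$ groups has fewer than $t$ members.
\end{proof}

\begin{proof}[Proof of the theorem on mean values]
Assume $\eps<1$, and put $n=|A|$ and $t=\lceil n^{\kappa/s}\rceil$. Remove lacunary sets of size $t$ from $A$ for as long as possible. By (\ref{Lacunary}), their total contribution to $\|A\|_{2s}$ is $O_s(nt^{-1/2})=O_s(n^{1-\kappa/2s})$. Lemma \ref{Covering} splits the rest of $A$ into parts $S_1,\dots,S_m$ with $m\ll_{d,s}t$. Let $\theta=(\kappa-\eps/2)/2s$. When $s$ is large in terms of $d$ and $\eps$, Lemma \ref{Good}, Corollary \ref{RegularCase} and concavity give
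\[\sum_{i=1}^m\|S_i\|_{2s}\leq2\sum_{i=1}^m|S_i|^{1-\theta}\leq2m^\theta n^{1-\theta}.\]
Adding the two contributions and raising to the power $2s$, we find that
\[J_s(A)\ll_{d,s}t^\kappa n^{2s-\kappa+\eps/2}\ll_{d}n^{2s-\kappa+\eps/2+\kappa^2/s}.\]
This is the stated bound once $s\geq2\kappa^2/\eps$.
\end{proof}

\begin{proof}[Proof of Main theorem]
Write $X=F(A,B)$ and $N=|A||B|$. Take $\gamma$ and $\sigma$ from Lemma \ref{Differencing}, and take $s=s(d,\eps)$ from the theorem on mean values, applied with $\eps/2$. Fix $a'\in A$ and $b'\in B$, and form the $s$-fold sumsets
\[U=s(\gamma(A)-\gamma(a')),\qquad V=s(\sigma(B)-\sigma(b')).\]
Then $|U||V|\gg_{d,\eps}N^{\kappa-\eps/2}$. A non-zero linear combination of the coordinates of $\gamma$ is a non-constant polynomial of degree at most $d<|A|$, so it is not constant on $A$. Since $U$ contains $\gamma(A)-\gamma(a')$, it spans $\RR^r$, and likewise so does $V$.

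By Lemma \ref{Differencing} and bilinearity, every dot product between $U$ and $V$ lies in $\Lambda=2s^2X-2s^2X$. With $m=2^{d+3}s^2$, Lemma \ref{DotProducts} therefore yields
\begin{equation}\label{Signed}
|mX-mX|\geq(|U||V|)^{1/r}\gg_{d,\eps}N^{\frac{r+1}{2}-\frac\eps2}.
\end{equation}

Let $l=\lceil4md/\eps\rceil$ and $k=2^l$. If $|kX|>N^d$ we are done, as $(r+1)/2\leq d$. If not, the $l$ ratios $|2^{j+1}X|/|2^jX|$ with $0\leq j<l$ have product at most $N^d$. So one of the sumsets $Y=2^jX$ satisfies $|Y+Y|\leq N^{d/l}|Y|$. Now $Y$ contains a translate of $X$, and $kX$ contains a translate of $Y$, so Theorem \ref{PlunneckeRuzsa} gives
\[|mX-mX|\leq|mY-mY|\leq N^{2md/l}|Y|\leq N^{\eps/2}|kX|.\]
Comparing this with (\ref{Signed}), we obtain $|kX|\gg_{d,\eps}N^{(r+1)/2-\eps}$.
\end{proof}

When $p$ is not an integer, $(x-y)^p$ behaves like a polynomial of infinite rank, and Corollary \ref{RegularCase} can be used in any dimension we please.

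\begin{proof}[Proof of the theorem for non-integral $p$]
Let $X=\{|a-a'|^p:a,a'\in A\}$, so that $|\Delta_p(A^k)|=|kX|$, which is non-decreasing in $k$. Fix an integer $r\geq4b+1$, and let $s\geq r$ be large in terms of $p$ and $r$. We show that $|sX|\gg n^b$, where $n=|A|$ and the implied constants depend on $p$, $r$ and $s$. We may assume $n\geq2r$. Let $a_1>\dots>a_r$ be the $r$ smallest elements of $A$, and translate so that $a_1=0$. Then $A$ has at least $n/2$ positive elements.

Suppose these meet at least $\sqrt n$ of the intervals $[2^h,2^{h+1})$. Then $X$ contains $\Omega(\sqrt n)$ positive numbers, each at least $2s$ times the one before. As in (\ref{Lacunary}), their $s$-fold sums are distinct up to reordering, so $|sX|\gg n^{s/2}\geq n^b$.

Otherwise some interval $[2^h,2^{h+1})$ contains a set $S\subset A$ with $|S|\geq\sqrt n/2$. Consider the curve
\[\gamma(x)=((x-a_1)^p,\dots,(x-a_r)^p).\]
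Substitute $x=2^h(1+u)$ with $u\in[0,1]$, and put
\[\beta_j=\frac{2^h}{2^h-a_j}\in(0,1],\qquad\phi(\beta,u)=\int_0^u(1+\beta v)^{p-1}\,dv.\]
The $\beta_j$ are distinct, $\beta_1=1$, and $\gamma$ is an invertible affine image of the curve with coordinates $\phi(\beta_j,u)$. We have $\partial_u^i\phi=c_i\beta^{i-1}(1+\beta u)^{p-i}$, where $c_i=(p-1)\cdots(p-i+1)\neq0$. Vandermonde's formula, applied to the numbers $\beta_j/(1+\beta_ju)$, then gives
\[\det\lr{\partial_u^i\phi(\beta_j,u)}_{i,j=1}^r=\prod_ic_i\prod_j(1+\beta_ju)^{p-r}\prod_{i<j}(\beta_j-\beta_i).\]
Replace the $j$th coordinate by the divided difference of $\phi(\cdot,u)$ at $\beta_1,\dots,\beta_j$. This is a triangular linear map which divides the determinant by $\prod_{i<j}(\beta_j-\beta_i)$, leaving it bounded away from zero. Since $\phi$ is smooth on $[0,1]^2$, the mean value theorem for divided differences bounds the $C^{r+1}$ norm of the new curve in terms of $p$ and $r$. Its first coordinate has derivative $(1+u)^{p-1}$, so we may reparametrize as in Lemma \ref{Good} to obtain an $M$-regular graph with $M=M(p,r)$.

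Each coordinate of a point of $s\gamma(S)$ lies in $sX$. By Cauchy-Schwarz and Corollary \ref{RegularCase} with $\eps=1$,
\[|sX|^r\geq|s\gamma(S)|\geq\frac{|S|^{2s}}{J_s(S)}\gg n^{(\kappa-1)/2}.\]
Since $(\kappa-1)/2r\geq(r-1)/4\geq b$, we again have $|sX|\gg n^b$.
\end{proof}

\section{Acknowledgments}
The strategy of differencing, applying a sum-product estimate and finishing with the Pl\"unnecke-Ruzsa inequality is due to Hanson \cite{H}. The tree dichotomy is adapted from P\'alv\"olgyi and Zhelezov \cite{PZ}. The choice of a sumset $2^jX$ with small doubling is a standard device, used for instance in \cite{BRZ}.

\end{document}
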